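# De Jong's conjecture and bounded-conductor finiteness for every prime ℓ ≠ p

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove de Jong's conjecture on arithmetic fundamental groups in every rank and every coefficient characteristic ℓ ≠ p, including the open case ℓ = 2. The proof rests on a converse theorem modulo an ideal and does not use geometric Langlands theory. We deduce that every irreducible mod ℓ local system on a curve over a finite field comes from a cusp form. We also prove the Moon–Taguchi finiteness conjecture for all ℓ ≠ p, and its extension to varieties of any dimension with bounded wild ramification.

## 1. Introduction

Let $k=\mathbb F_q$ have characteristic $p$, and let $\ell\ne p$ be a prime. For a $k$-scheme $Y$, write $\bar Y=Y\otimes_k\bar k$. All representations are continuous. A *twist* is a tensor product with a character of $\mathrm{Gal}(\bar k/k)$. A representation $\rho$ of $\pi_1(Y)$ is *geometric* if $\rho(\pi_1(\bar Y))=\rho(\pi_1(Y))$.

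### Known results

Moon and Taguchi [MT] conjectured that a global function field has only finitely many semisimple geometric Galois representations into $GL_n(\overline{\mathbb F}_\ell)$ with bounded Artin conductor. They also allowed $\ell=p$, where Luo and Xu [LX] recently found counterexamples. For $\ell\neq p$, Luo [Lu1] proved the conjecture when $\ell$ is odd or $n=2$. In [Lu2] he conjectured a version for normal varieties, and proved it for odd $\ell$ in the cases of curves and of tame ramification.

The underlying problem is de Jong's conjecture [dJ], which is Theorem 1 below. De Jong proved it for $n\le2$. Böckle and Khare [BK] proved it under hypotheses on the residual image. Gaitsgory [Ga] used geometric Langlands theory to treat $\ell>2n$ and sketched the case of all odd $\ell$. As he states, his argument assumes a theory of $\mathbb F((t))$-sheaves and a geometric Satake equivalence for them. The case $\ell=2$, $n\geq3$ has remained open.

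### New results

**Theorem 1 (de Jong's conjecture).** *Let $Y$ be a normal geometrically connected variety over $k$, and let $\mathbb F$ be a finite field of characteristic $\ell\ne p$. For every $\rho:\pi_1(Y)\to GL_n(\mathbb F((t)))$, the group $\rho(\pi_1(\bar Y))$ is finite.*

**Theorem 2.** *Let $U$ be a smooth geometrically connected curve over $k$.*

*(a) Every irreducible $\pi_1(U)\to GL_n(\overline{\mathbb F}_\ell)$ is the reduction of the Galois representation attached to a cuspidal automorphic representation of $GL_n$ unramified on $U$.*

*(b) Given $n$ and a bound on the Swan conductors, the number of these representations up to twist is finite and bounded independently of $\ell$.*

*(c) The Moon–Taguchi conjecture holds for every $n$, every conductor and every $\ell\ne p$.*

Together with [LX], this settles the function field conjecture. For each $n\ge2$, it holds for all function fields of characteristic $p$ if and only if $\ell\ne p$.

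Let $D$ be an effective Cartier divisor supported on the boundary of a compactification of $Y$. A representation has *ramification bounded by $D$* if, on every smooth curve mapping to $Y$, its slopes at each boundary point are at most the multiplicity of the pullback of $D$ at that point.

**Theorem 3 ([Lu2, Conjecture 1.1]).** *Let $Y$ be a normal geometrically connected variety over $k$. Among the representations $\pi_1(Y)\to GL_n(\overline{\mathbb F}_\ell)$ with ramification bounded by $D$, there are only finitely many semisimple geometric ones up to isomorphism, and only finitely many irreducible ones up to twist.*

These results follow from an automorphy theorem with no hypothesis on the residual representation. Let $X$ be a smooth projective geometrically connected curve over $k$, with function field $F$ and adèle ring $\mathbb A$. Let $\mathcal O$ be the ring of integers of a finite extension of $\mathbb Q_\ell$ containing $\mu_p$ and a square root $q^{1/2}$. We take the positive root if $q$ is a square.

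**Theorem 4.** *Let $A$ be a complete noetherian local $\mathcal O$-algebra with the same residue field as $\mathcal O$. Let $n\ge3$, let $\rho:\pi_1(X)\to SL_n(A)$ be any representation, and let $o$ be any place of $F$. There are a principal congruence subgroup $J\subset GL_n(O_o)$ and a function*
$$f:GL_n(F)\backslash GL_n(\mathbb A)\Big/J\prod_{v\ne o}GL_n(O_v)\longrightarrow A$$
*which takes a unit value and satisfies, for the standard Hecke operators at all $v\neq o$,*
$$T_{v,i}f=q_v^{i(n-i)/2}\,\mathrm{tr}\big(\wedge^i\rho(\mathrm{Fr}_v)\big)\,f .$$

Theorems 1 and 2 are new for $\ell=2$ and $n\ge3$. For odd $\ell$ their proofs are independent of [Ga]. To my knowledge, Theorems 3 and 4 are new for every $\ell$. The number field conjecture of Khare and Moon is not addressed.

### Method

The framework is the converse theorem of Cogdell and Piatetski-Shapiro [CPS], as used in Deligne's recurrence principle [Lau, La]. Local converse theorems in families appear in [HM]. The idea of deducing Theorem 1 from automorphy is de Jong's.

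With torsion coefficients there is no spectral decomposition. Three steps replace it.

1. We lift the matrices $\rho(\mathrm{Fr}_v)$ to characteristic zero independently of one another, and prove that the resulting complex representation is automorphic modulo an ideal.
2. We test only against forms on $GL_{n-1}$ that are simple supercuspidal at $o$. Their Hecke algebra carries a true Galois representation $\sigma$.
3. The sheaf $\rho\otimes\sigma$ need not lift to characteristic zero, but its cohomology lifts together with the boundary maps. This gives an exact functional equation and cancels the poles of the local zeta integrals.

The integral constructions divide only by powers of $p$, so $\ell=2$ plays no special role.

## 2. Notation and quoted results

For a place $v$ we use the usual notation $F_v,O_v,\varpi_v,q_v$, and write $I_v$ for the inertia group. Geometric Frobenius elements are $\mathrm{Fr}_v$ at $v$ and $\phi$ over $k$. For idèles, $|a|=q^{-\deg a}$. We write $L$-functions in the variable $T=q^{-s}$, and put $T^*=1/(qT)$.

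Put $G=GL_n$, $m=n-1$ and $H=GL_m$. Embed each $GL_j$ in the upper left corner of $G$. Let $N_j\subset GL_j$ be the upper unipotent group, and let $P_j=N_jGL_{j-1}$ be the mirabolic subgroup.

Choose $\psi:\mathbb A/F\to\mu_p$ with $\psi_o$ trivial on $\varpi_oO_o$ but not on $O_o$. For unipotent $u$, put $\psi(u)=\psi(\sum u_{i,i+1})$. Let $I^+\subset H(O_o)$ be the pro-$p$ group of matrices that are upper unipotent modulo $\varpi_o$. It has the character
$$\chi(x)=\psi_o(x_{12}+\dots+x_{m-1,m}+\varpi_o^{-1}x_{m1}).$$

**(A) The Langlands correspondence** [La, Théorème VI.9, Corollaire VII.5]. Cuspidal representations $\tau$ of $GL_r(\mathbb A)$ with central character of finite order correspond bijectively to irreducible, finitely ramified, $r$-dimensional $\overline{\mathbb Q}_\ell$-representations $\sigma_\tau$ with determinant of finite order. This is compatible with the local correspondence at every place. In particular, all local $L$-factors and conductors agree.

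**(B) Simple supercuspidals** [GR, BH]. An irreducible representation of $H(F_o)$ containing the character $\chi^{-1}$ of $I^+$ is supercuspidal. Its Langlands parameter is irreducible with Swan conductor $1$.

**(C) Rankin–Selberg integrals** [JPSS]. Let $\Pi_v$ be an irreducible principal series of $G(F_v)$, induced from unramified characters $\mu_1,\dots,\mu_n$. Let $\tau_v$ be an irreducible generic representation of $H(F_v)$. The $L$- and $\varepsilon$-factors of $\Pi_v\times\tau_v$ are the products of those of the $\tau_v\otimes\mu_i$.

Let $W$ and $W'$ be Whittaker functions of $\Pi_v$ and $\tau_v$, for $\psi_v$ and $\psi_v^{-1}$ respectively. Put
$$\Psi_v(W,W';T)=\int_{N_m(F_v)\backslash H(F_v)}W(h)W'(h)|\det h|^{s-1/2}dh .$$
Write $\widetilde W(g)=W(w\,{}^tg^{-1})$, where $w$ is the antidiagonal permutation matrix, and define $\widetilde W'$ likewise. Then
$$\frac{\Psi_v(\widetilde W,\widetilde W';T^*)}{L(\Pi_v^\vee\times\tau_v^\vee,T^*)}=\omega_{\tau_v}(-1)^{n-1}\,\varepsilon(\Pi_v\times\tau_v,T,\psi_v)\,\frac{\Psi_v(W,W';T)}{L(\Pi_v\times\tau_v,T)},$$
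and both quotients are Laurent polynomials. For normalized unramified data, $\Psi_v$ equals the $L$-factor.

In (D) and (E), $S$ is a finite set containing all places where $\psi_v$ does not have conductor $O_v$, and $U=X\smallsetminus S$. The ring $R$ is a local $\mathcal O$-algebra of finite cardinality, and $V$ is a lisse sheaf of finite free $R$-modules on $U$.

**(D) The trace formula** [De, "Rapport" and "Fonctions $L$ mod $\ell^n$"]. The complex $R\Gamma_c(\bar U,V)$ is perfect and commutes with change of $R$. Moreover,
$$\prod_{v\notin S}\det(1-T^{\deg v}\mathrm{Fr}_v\mid V)^{-1}=\det(1-T\phi\mid R\Gamma_c(\bar U,V))^{-1}.$$
Suppose the residual representation of $V$ has no geometric invariants or coinvariants. Then, by perfectness and Poincaré duality, $H^*_c(\bar U,V)$ and $H^*(\bar U,V)$ are free and concentrated in degree $1$. Also $H^1(\bar U,V)$ is dual to $H^1_c(\bar U,V^\vee(1))$.

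**(E) Yasuda's product formula** [Y1, Y2]. There are local constants $\varepsilon_0(V_v,\psi_v)$, which are units in the strict henselization of $R$, such that
$$\det(-\phi\mid R\Gamma_c(\bar U,V))^{-1}=q^{(1-g_X)\,\mathrm{rk}V}\prod_{v\in S}\varepsilon_0(V_v,\psi_v).$$
Here $g_X$ is the genus. If $V'_v$ is unramified, then
$$\varepsilon_0(V'_v\otimes V_v,\psi_v)=\det(\mathrm{Fr}_v\mid V'_v)^{a}\,\varepsilon_0(V_v,\psi_v)^{\mathrm{rk}V'_v},$$
where the integer $a$ depends only on $V_v$ and $\psi_v$.

We use (E) only through the following consequence. For any $\rho:\pi_1(X)\to SL_n(R)$,
$$\det(-T\phi\mid R\Gamma_c(\bar U,\rho\otimes V))=\det(-T\phi\mid R\Gamma_c(\bar U,V))^n. \tag{1}$$
The coefficients agree by (E). The powers of $T$ agree by the Grothendieck–Ogg–Shafarevich formula.

## 3. Reduction of Theorem 4 to a congruence

Write $A=\Lambda/\mathfrak a$ with $\Lambda=\mathcal O[[x_1,\dots,x_r]]$. By adding a variable, we may assume $\mathfrak a\ne0$. The ring $\Lambda$ is a domain of characteristic zero with the cardinality of the continuum. Fix an embedding $\Lambda\subset\mathbb C$ with $q^{1/2}>0$, and take $\overline{\mathbb Q}_\ell$ inside $\mathbb C$.

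For each place $v$, choose a lift $g_v\in SL_n(\Lambda)$ of $\rho(\mathrm{Fr}_v)$. Since $\mathfrak a$ is infinite, these lifts are Zariski dense in $SL_n(\mathbb C)$. So we may assume that no two eigenvalues of $g_v$ have ratio $q_v$. The unramified principal series $\Pi_v$ with Satake parameter $g_v$ is then irreducible and generic, with trivial central character.

By Shintani's formula [Sh], $\Pi_v$ has a spherical Whittaker function $W_v^\circ$ that is $\Lambda$-valued and takes the value $1$. When $\psi_v$ has conductor $O_v$, we normalize it by $W_v^\circ(1)=1$.

**Lemma 5.** *There is a $\Lambda$-valued Whittaker function $W_o$ of $\Pi_o$ such that $W_o(1)=1$ and $W_o(gx)=\chi(x)W_o(g)$ for $x\in I^+$.*

*Proof.* We run the usual Kirillov model argument over $\Lambda$. Let $\mathcal W$ be the module of $\Lambda$-valued Whittaker functions of $\Pi_o$. Let $0\le j\le m$, and let $\eta:GL_j(F_o)\to\Lambda$ be smooth, left $(N_j,\psi)$-equivariant and compactly supported modulo $N_j$. We claim that $\eta$ is the restriction of an element of $\mathcal W$.

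For $j=0$, use a translate of $W_o^\circ$. Let $j>0$, and write $r(h)$ for the last row of $h\in GL_j(F_o)$. Let $u(y)$ be the unipotent matrix with $y\in F_o^j$ in column $j+1$. Then $W(hu(y))=\psi_o(r(h)y)W(h)$. By Fourier inversion over $\mathbb Z[1/p,\mu_p]$, the restrictions of elements of $\mathcal W$ are stable under multiplication by $\mathbf 1_C(r(h))$, for any compact open $C\subset F_o^j$.

Given $h_0\in GL_j(F_o)$, induction provides $W\in\mathcal W$ agreeing with $\eta$ on $P_j(F_o)h_0$. By smoothness, they agree whenever $r(h)$ is near $r(h_0)$. A finite partition of the compact set $r(\operatorname{supp}\eta)$ proves the claim.

Now take $j=m$, and let $\eta$ be supported on $N_m(F_o)I^+$ with $\eta(ux)=\psi_o(u)\chi(x)$. Extend it to an element of $\mathcal W$, and average against $\chi^{-1}$ over the pro-$p$ group $I^+$. ∎

Put $W=W_o\prod_{v\ne o}W_v^\circ$, and define
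$$\Theta(g)=\sum_{\gamma\in N_m(F)\backslash H(F)}W(\gamma g),\qquad \Theta'(g)=\sum_{\gamma\in N_m(F)\backslash H(F)}\widetilde W(\gamma\,{}^tg^{-1}).$$

These sums are finite. Indeed, fix $g$ and write $h\in H(\mathbb A)$ in Iwasawa form, with diagonal part $(a_1,\dots,a_m)$. Put $a_n=1$. If $W(hg)\neq0$, the divisors of the $a_i/a_{i+1}$ are bounded below by a fixed divisor. Now $\deg\det h=\sum_i i\deg(a_i/a_{i+1})$. So $\deg\det h$ is bounded below on the support, and in each degree the support is compact modulo $N_m(F)$. The same holds for $\widetilde W$.

Thus $\Theta$ and $\Theta'$ are $\Lambda$-valued. Both are invariant under the centre. The function $\Theta$ is left invariant under $P_n(F)$, and $\Theta'$ is left invariant under ${}^tP_n(F)$. Let $\mathbb A^o$ denote the adèles away from $o$.

**Proposition 6.** *For every $g\in G(\mathbb A^o)$, we have $\Theta(g)\equiv\Theta'(g)\pmod{\mathfrak a}$.*

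*Proof of Theorem 4, given Proposition 6.* Let $J$ be a principal congruence subgroup of positive level fixing $W_o$. Put $\mathcal G=J\times G(\mathbb A^o)$. Then $\Theta\equiv\Theta'$ on $\mathcal G$. Every element of $G(F)\cap\mathcal G$ factors, in blocks of sizes $m$ and $1$, as
$$\begin{pmatrix}a&b\\c&d\end{pmatrix}=\begin{pmatrix}a-bd^{-1}c&b\\0&d\end{pmatrix}\begin{pmatrix}1&0\\d^{-1}c&1\end{pmatrix}.$$
Both factors lie in $G(F)\cap\mathcal G$. The first preserves $\Theta$ and the second preserves $\Theta'$. Hence $\Theta\bmod\mathfrak a$, restricted to $\mathcal G$, is left invariant under $G(F)\cap\mathcal G$.

By weak approximation, $G(\mathbb A)=G(F)\mathcal G$. So this restriction extends to a left $G(F)$-invariant function $f$ on $G(\mathbb A)$. It inherits its level and its Hecke eigenvalues from $W$.

Integrating one column at a time, starting with the last, gives the standard identity
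$$\int_{N_n(F)\backslash N_n(\mathbb A)}\Theta(ug)\psi(u)^{-1}du=W(g).$$
Choose $g\in G(\mathbb A^o)$ with $W(g)=1$. The integral is a finite average with $p$-power denominator. By weak approximation, the representatives $u$ can be taken in $\mathcal G$. So $1$ is a $\Lambda$-linear combination of values of $\Theta$ on $\mathcal G$. Since $\Lambda$ is local, one of these values is a unit. ∎

## 4. Proof of Proposition 6

Replace $W$ by its right translate by $g$, and write $W=\prod W_v$. The factor $W_o$ is unchanged. By Krull's intersection theorem, it suffices to prove
$$\Theta(1)\equiv\Theta'(1)\pmod{\mathfrak b} \tag{2}$$
for every proper ideal $\mathfrak b\supset\mathfrak a$ of finite index.

Choose a finite set $S\ni o$ outside which $W_v=W_v^\circ$ and $\psi_v$ has conductor $O_v$. Put $U=X\smallsetminus S$. Choose a compact open subgroup $K=\prod K_v\subset H(\mathbb A)$ such that $K_o=I^+$, $K_v=H(O_v)$ for $v\notin S$, and $K_v$ fixes $W_v$ for $v\ne o$. View $\chi$ as a character of $K$, and give $K$ volume $1$.

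### Step 1. Test functions

Fix an idèle $z$ of positive degree, viewed in the centre of $H(\mathbb A)$. Let $\mathcal S$ be the module of functions
$$\xi:H(F)z^{\mathbb Z}\backslash H(\mathbb A)\to\mathcal O,\qquad \xi(hx)=\chi(x)^{-1}\xi(h)\quad(x\in K).$$

All such functions, and their complex-valued analogues, are cuspidal. To see this, let $N$ be the unipotent radical of a standard maximal parabolic, and let $w$ be a permutation matrix. Then $w^{-1}Nw$ contains one of the root groups $(1,2),\dots,(m-1,m),(m,1)$. So $\chi$ is nontrivial on $I^+\cap w^{-1}N(F_o)w$. Every element of $H(F_o)$ has the form $bwx$ with $b$ upper triangular and $x\in I^+$. Hence the constant term along $N$ vanishes everywhere.

By Harder's theorem [Ha], $\mathcal S$ is therefore free of finite rank. Moreover, $\mathcal S\otimes_{\mathcal O}\mathbb C$ is the sum of the $(K,\chi^{-1})$-eigenspaces of finitely many cuspidal representations $\tau$. Their central characters have finite order.

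Define the formal series
$$Z(\xi)=\int_{H(F)\backslash H(\mathbb A)}\Theta(h)\,\xi(h)\,(q^{1/2}T)^{\deg\det h}\,dh,$$
and define $Z'(\xi)$ in the same way using $\Theta'$. Each coefficient is a finite sum, with weights $|H(F)\cap hKh^{-1}|^{-1}$. These finite groups embed in $I^+$, so they are $p$-groups. With $\mathcal S^*=\mathrm{Hom}_{\mathcal O}(\mathcal S,\Lambda)$, we obtain
$$Z\in\mathcal S^*((T)),\qquad Z'\in\mathcal S^*((T^{-1})).$$
We will prove that, coefficient by coefficient,
$$Z\equiv Z'\pmod{\mathfrak b\mathcal S^*}. \tag{3}$$

This implies (2). If $\chi$ is nontrivial on $H(F)\cap K$, then $\Theta(1)=\Theta'(1)=0$. Otherwise, take $\xi$ supported on $H(F)z^{\mathbb Z}K$ with $\xi(1)=1$. The coefficients of $T^0$ in $Z(\xi)$ and $Z'(\xi)$ are then $\Theta(1)$ and $\Theta'(1)$, divided by the same power of $p$.

### Step 2. The Galois representation over the Hecke algebra

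Let $\mathbb T\subset\mathrm{End}_{\mathcal O}(\mathcal S)$ be the $\mathcal O$-algebra generated by the spherical Hecke operators outside $S$. It is reduced, finite and flat over $\mathcal O$. We may prove (3) one local factor at a time. So we replace $\mathbb T$ by a local factor and $\mathcal S$ by the corresponding summand.

By (A) and (B), every $\sigma_\tau$ has all its slopes at $o$ equal to $1/m$. The same holds for its reduction, because wild inertia is pro-$p$. A subrepresentation of the reduction of dimension $j$ has Swan conductor $j/m$, which must be an integer. So the reduction is absolutely irreducible.

By Chebotarev's theorem, the traces of $\prod_\tau\sigma_\tau$ lie in $\mathbb T$. Carayol's theorem [Ca, Théorème 2] says that such a residually absolutely irreducible representation descends to the complete local ring containing its traces. We obtain
$$\sigma:\pi_1(U)\to GL_m(\mathbb T)$$
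specializing to every $\sigma_\tau$. Wild inertia at $o$ has no invariants or coinvariants on its residual representation. By (D) and passage to the limit, $H^1_c(\bar U,\sigma)$ is free over $\mathbb T$ and commutes with specialization. Put
$$e=\det(-T\phi\mid H^1_c(\bar U,\sigma))\in\mathbb T^\times T^{\mathbb Z}.$$

Let $B=\mathbb T\otimes_{\mathcal O}\Lambda$ and $B_0=B/\mathfrak bB$. Both rings are local, and $B_0$ is finite. The module $\mathcal S^*$ is a $B$-module. Each $\tau$ defines a homomorphism $B\to\mathbb C$, and a subscript $\tau$ will denote base change along it. Define
$$L=\prod_{v\notin S}\det\big(1-T^{\deg v}g_v\otimes\sigma(\mathrm{Fr}_v)\big)^{-1}\in B[[T]]^\times,$$
$$L'=\prod_{v\notin S}\det\big(1-(T^*)^{\deg v}(g_v\otimes\sigma(\mathrm{Fr}_v))^{-1}\big)^{-1}\in B[[T^{-1}]]^\times.$$
Set
$$\Psi=L^{-1}Z\in\mathcal S^*((T)),\qquad \Psi'=L'^{-1}Z'\in\mathcal S^*((T^{-1})).$$

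Let $\xi\in\mathcal S\otimes\mathbb C$ be a pure tensor in some $\tau$, with $\psi^{-1}$-Whittaker function $\prod W_{\xi,v}$. The usual unfolding and the unramified calculation in (C) give
$$\Psi(\xi)=\prod_{v\in S}\Psi_v(W_v,W_{\xi,v};T),\qquad \Psi'(\xi)=\prod_{v\in S}\Psi_v(\widetilde W_v,\widetilde W_{\xi,v};T^*). \tag{4}$$
For the second formula, first substitute $h\mapsto{}^th^{-1}$. The same local measures occur in both formulas. No convergence is needed, because the unfolded integrands have compact support in each degree.

### Step 3. Cohomology and its boundary maps

Let $V=\rho\otimes\sigma$, regarded as a lisse sheaf of free $B_0$-modules on $U$. Since $\rho$ is unramified at $o$, the residual representation of $V$ has no geometric invariants or coinvariants. By (D), the modules
$$M_0=H^1_c(\bar U,V),\qquad M_0'=H^1(\bar U,V)$$
are free. The trace formula for $V$ and $V^\vee$, together with duality, gives
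$$L\equiv\det(1-T\phi\mid M_0),\qquad L'\equiv\det(1-(T\phi)^{-1}\mid M'_0)\pmod{\mathfrak b}. \tag{5}$$

For $v\in S$, let $F'_v$ be obtained from $F_v$ by adjoining a compatible system of $\ell$-power roots of $\varpi_v$. This extension is totally ramified. Its inertia group $I'_v$ has pro-order prime to $\ell$, and $I_v/I'_v\cong\mathbb Z_\ell$. Choose $\mathrm{Fr}_v$ in the absolute Galois group of $F_v'$.

Locally, $V$ lifts to $B$. Namely, let $\mathcal V_v$ be the tensor product of $\sigma|_{F_v}$ with the unramified representation $\mathrm{Fr}_v\mapsto g_v$. Consider the complex
$$C_v=\big[\mathcal V_v^{I'_v}\xrightarrow{\ d\ }Z^1(I_v/I'_v,\mathcal V_v^{I'_v})\big],$$
where $Z^1$ denotes continuous cocycles and $d$ is the coboundary. It carries an action of $\mathrm{Fr}_v$ and computes $H^*(I_v,\mathcal V_v)$.

The group $I_v'$ acts through a finite group of order prime to $\ell$, so the first term is a direct summand of $\mathcal V_v$. Evaluation at a generator of $I_v/I'_v$ identifies the second term with the first as a module. Both terms are therefore free, and their formation commutes with base change. Put
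$$C=[C^0\xrightarrow{\ d\ }C^1]=\bigoplus_{v\in S}\mathrm{Ind}_{\langle\phi^{\deg v}\rangle}^{\langle\phi\rangle}C_v,\qquad C_0=C\otimes_BB_0,$$
where $\phi^{\deg v}$ acts on $C_v$ as $\mathrm{Fr}_v$.

Let $Y=\coprod_{v\in S}\operatorname{Spec}F_v$ and $Y'=\coprod_{v\in S}\operatorname{Spec}F'_v$. We use relative cohomology for the maps $\bar Y'\to\bar Y\to\bar U$, with coefficients in $V$. Then
$$H^*(\bar U,\bar Y)=H_c^*(\bar U),\qquad H^0(\bar Y')=C_0^0,\qquad H^1(\bar Y,\bar Y')=C_0^1.$$
Also $H^1(\bar Y')=0$ and $H^0(\bar Y,\bar Y')=0$.

Put $E_0=H^1(\bar U,\bar Y')$. Recall that $H^0(\bar U)=H_c^2(\bar U)=0$. The long exact sequences of the pair $(\bar U,\bar Y')$ and of the triple thus become $\phi$-equivariant exact sequences
$$0\to C_0^0\xrightarrow{\ i_0\ }E_0\to M_0'\to0,\qquad 0\to M_0\to E_0\xrightarrow{\ \pi_0\ }C_0^1\to0,$$
with $\pi_0i_0=d$. In particular, $E_0$ is free and $i_0$ is split injective.

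### Step 4. Lifting the cohomology

**Lemma 7.** *The diagram $C_0^0\to E_0\to C_0^1$, with its action of $\phi$, lifts to a $\phi$-equivariant diagram of finite free $B$-modules*
$$C^0\xrightarrow{\ i\ }E\xrightarrow{\ \pi\ }C^1$$
*in which $i$ is split injective, $\pi$ is surjective and $\pi i=d$.*

*Proof.* Choose a module splitting $E_0=M_0\oplus C_0^1$. Let $M$ be a free $B$-module lifting $M_0$. Put $E=M\oplus C^1$, with projection $\pi$.

Write $i_0=(a_0,d)$, lift $a_0$ to $a:C^0\to M$, and put $i=(a,d)$. This map is injective modulo the maximal ideal of $B$, so it has a retraction $r:E\to C^0$.

On $E_0$, Frobenius has the form $(\beta_0,\phi\pi_0)$, where $\beta_0:E_0\to M_0$ satisfies $\beta_0i_0=a_0\phi$. Choose any lift $\beta_1$ of $\beta_0$, and set
$$\beta=\beta_1+(a\phi-\beta_1i)r .$$
Then $\beta$ lifts $\beta_0$, and $\beta i=a\phi$. Define Frobenius on $E$ to be $(\beta,\phi\pi)$. It commutes with $\pi$ by construction, and with $i$ because $\phi d=d\phi$. It is invertible because its reduction is. ∎

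Put $M=\ker\pi$ and $M'=\operatorname{coker}i$. These are free $B$-modules lifting $M_0$ and $M'_0$ together with their Frobenius actions. Define
$$Q=\det(1-T\phi\mid M),\qquad Q'=\det(1-(T\phi)^{-1}\mid M'),\qquad u=\frac{e^n}{\det(-T\phi\mid M)} .$$
By (5) and (1),
$$Q\equiv L,\qquad Q'\equiv L',\qquad u\equiv1\pmod{\mathfrak b}. \tag{6}$$

### Step 5. An exact functional equation

**Lemma 8.** *The series $Q\Psi$ and $Q'\Psi'$ are Laurent polynomials, and $Q'\Psi'=u\,Q\Psi$.*

*Proof.* The module $\mathcal S^*$ embeds in the dual of $\mathcal S\otimes\mathbb C$. So it suffices to evaluate on a pure tensor $\xi$ in some $\tau$.

Let $h^0$ and $h^1$ be the kernel and cokernel of $d_\tau$. The formation of $M$ and $M'$ commutes with base change. The kernel–cokernel sequence of $d_\tau=\pi_\tau i_\tau$ is therefore
$$0\to h^0\to M_\tau\to M'_\tau\to h^1\to0 .$$
Let $\mathcal P$ be the image of the middle map.

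By construction, $h^j=\bigoplus_{v\in S}\mathrm{Ind}\big(\mathbb C^n\otimes H^j(I_v,\sigma_\tau)\big)$, with $\mathrm{Fr}_v$ acting on $\mathbb C^n$ by $g_v$. Also $H^1(I_v,\sigma_\tau)=(\sigma_\tau)_{I_v}(-1)$. Hence (A) and (C) give
$$L_S:=\prod_{v\in S}L(\Pi_v\times\tau_v,T)=\det(1-T\phi\mid h^0)^{-1},$$
$$L'_S:=\prod_{v\in S}L(\Pi_v^\vee\times\tau_v^\vee,T^*)=\det(1-(T\phi)^{-1}\mid h^1)^{-1}.$$
It follows that
$$(Q\Psi)(\xi)=\det(1-T\phi\mid\mathcal P)\,\frac{\Psi(\xi)}{L_S},\qquad (Q'\Psi')(\xi)=\det(1-(T\phi)^{-1}\mid\mathcal P)\,\frac{\Psi'(\xi)}{L'_S}. \tag{7}$$
By (4) and (C), these are Laurent polynomials.

Since $\det g_v=1$ and $\varepsilon$-factors are monomials, we have $\varepsilon(\Pi_v\times\tau_v,T,\psi_v)=\varepsilon(\tau_v,T,\psi_v)^n$. Also $\prod_{v\in S}\omega_{\tau_v}(-1)=1$. So (C) gives
$$\Psi'(\xi)/L_S'=\varepsilon(\tau,T)^n\,\Psi(\xi)/L_S, \tag{8}$$
where $\varepsilon(\tau,T)$ is the global $\varepsilon$-factor.

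Compare the Godement–Jacquet functional equation of $\tau$ with Grothendieck's functional equation of $\sigma_\tau$. The complete $L$-functions agree by (A). With $j:U\to X$ the inclusion, this gives
$$\varepsilon(\tau,T)=\det(-T\phi\mid H^1(\bar X,j_*\sigma_\tau))=\frac{e_\tau}{\prod_{v\in S}\det(-T^{\deg v}\mathrm{Fr}_v\mid\sigma_\tau^{I_v})}.$$
Using $\det g_v=1$ again, we obtain
$$\varepsilon(\tau,T)^n=\frac{e_\tau^n}{\det(-T\phi\mid h^0)}=u_\tau\det(-T\phi\mid\mathcal P). \tag{9}$$
Finally, $\det(1-T\phi\mid\mathcal P)=\det(-T\phi\mid\mathcal P)\det(1-(T\phi)^{-1}\mid\mathcal P)$. Together with (7), (8) and (9), this proves the lemma. ∎

Both $\Psi$ and $\Psi'$ have coefficients in $\mathcal S^*$. So (6) and Lemma 8 give
$$Z'=L'\Psi'\equiv Q'\Psi'=u\,Q\Psi\equiv Q\Psi\equiv L\Psi=Z\pmod{\mathfrak b\mathcal S^*}.$$
This is (3). Proposition 6 and Theorem 4 are proved. ∎

## 5. Proof of Theorem 1

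The form in Theorem 4 need not be cuspidal, so we need a statement about arbitrary eigenforms.

**Proposition 9.** *Let $\Omega$ be an algebraically closed field of characteristic $\ell$. Let $f\neq0$ be an $\Omega$-valued function on the double quotient in Theorem 4. Suppose $f$ is a Hecke eigenform at every $v\ne o$, with Satake parameters $\alpha_{v,1},\dots,\alpha_{v,n}$. Then there are an integer $N\ge1$ and elements $c_1,\dots,c_n\in\Omega^\times$ such that, as multisets,*
$$\{\alpha_{v,i}^N\}_i=\{c_i^{\deg v}\}_i\qquad\text{for all }v\ne o.$$

*Proof.* Constant terms are defined over $\Omega$, since they are averages over pro-$p$ groups. Choose a minimal standard parabolic $P\subseteq G$ with $f_P\ne0$, and let $M=\prod_{i=1}^r GL_{n_i}$ be its Levi subgroup. For some $x\in G(O_o)$, the function $f'(y)=\delta_P(y)^{-1/2}f_P(yx)$ is a nonzero cusp form on $M(\mathbb A)$. It has some level $K_M$ that is maximal away from $o$.

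The Satake transform makes the spherical Hecke algebra $\mathcal H_{M,v}$ a finite extension of $\mathcal H_{G,v}$. For $v\neq o$, the subalgebra $\mathcal H_{G,v}$ acts on $f'$ by the same character as on $f$.

Fix $v_1\ne o$, and let $z_i$ be $\varpi_{v_1}$ placed in the centre of the $i$-th block. The $z_i^{\pm1}$ act through $\mathcal H_{M,v_1}$, so $\Omega[z_1^{\pm1},\dots,z_r^{\pm1}]f'$ is finite-dimensional. Replace $f'$ by a common eigenvector of the $z_i$ in this space. Then $f'\in\beta\mathcal C$, where $\beta(y)=\prod b_i^{\deg\det y_i}$ for suitable $b_i\in\Omega^\times$, and $\mathcal C$ is the space of cusp forms of level $K_M$ invariant under all the $z_i$.

The elements of $\mathcal C$ are supported on a fixed finite set of double cosets modulo the $z_i$. Harder's argument [Ha] for this works over $\Omega$, as follows. Suppose one of the vector bundles defined by $y$ has a Harder–Narasimhan slope gap larger than $2g_X-2$ plus the degree of the level. Then the corresponding group of extensions with level structure vanishes. So the value of a form at $y$ equals a value of a constant term, which is zero for a cusp form. The remaining bundles are finite in number modulo the $z_i$.

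Thus $\mathcal C$ is finite-dimensional. It is defined, with its Hecke action, over $\mathbb F_\ell(q^{1/2})$. The Hecke operators on it therefore generate a finite ring. Hence all Satake parameters of eigenforms in $\mathcal C$ lie in a single finite field, so they are $N$-th roots of unity for a fixed $N$.

The Hecke translates of $f'$ span a subspace of $\beta\mathcal C$, which contains a common eigenvector of all the $\mathcal H_{M,v}$. So the $\alpha_{v,j}$ are the $b_i^{\deg v}$, each taken $n_i$ times, multiplied by $N$-th roots of unity. Take the $c_j$ to be the corresponding $b_i^N$. ∎

*Proof of Theorem 1.* We first make the standard reductions, as in [dJ]. We may replace $Y$ by a dense open subset or by a connected finite étale cover, enlarging $k$ accordingly. The image of $\rho$ is compact. So we may assume that $Y$ is smooth and affine, and that the image is a pro-$\ell$ subgroup of $GL_n(\mathbb F[[t]])$.

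The group $\Gamma=\rho(\pi_1(\bar Y))$ has finite Frattini quotient, because $H^1(\bar Y,\mathbb F_\ell)$ is finite. By Bertini's theorem, the corresponding cover stays connected over some smooth curve in $\bar Y$. The fundamental group of this curve surjects onto $\Gamma$. So we may assume that $Y$ is a curve.

At each boundary point $v$, the image of inertia is topologically generated by an element conjugate to its own $q_v$-th power. This element is quasi-unipotent, and so has finite order in characteristic $\ell$. After a further finite cover, $\rho$ therefore extends to a projective curve $X$. Adding $(\det\rho)^{-1}$ and a trivial character as summands, we may assume that $n\ge3$ and $\det\rho=1$.

Enlarge $\mathbb F$ and apply Theorem 4 with $A=\mathbb F[[t]]$. Then apply Proposition 9 with $\Omega$ an algebraic closure of $\mathbb F((t))$. The $c_i$ are units in a finite extension of $\mathbb F[[t]]$, since the $\alpha_{v,i}$ are. So $\gamma\mapsto c_i^{\deg\gamma}$ defines a continuous character of $\pi_1(X)$, trivial on $\pi_1(\bar X)$. By Chebotarev's theorem,
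$$\det(x-\rho(\gamma)^N)=\prod_i(x-c_i^{\deg\gamma})\qquad\text{for all }\gamma\in\pi_1(X).$$
For $\gamma\in\pi_1(\bar X)$, the matrix $\rho(\gamma)^N$ is thus unipotent, and $\rho(\gamma)$ has finite order.

The group $\pi_1(\bar X)$ has a finitely generated dense subgroup. The image of that subgroup is a finitely generated torsion linear group, so it is finite by Schur's theorem, which holds in every characteristic. Hence $\rho(\pi_1(\bar X))$ is finite. ∎

## 6. Proof of Theorem 2

**(a)** We follow de Jong's deformation argument [dJ, §3]. We let the determinant vary, which avoids the hypothesis $\ell\nmid n$.

Write $\pi_1(U)=\Delta\rtimes\widehat{\mathbb Z}$, with $\Delta=\pi_1(\bar U)$ and generator $\phi$. Let $\bar\rho$ be irreducible. Since $\widehat{\mathbb Z}$ is procyclic, Clifford theory shows that $\bar\rho$ is induced, from a constant field extension, from a representation that is irreducible on $\Delta$. To construct a lift, we may therefore assume that $\bar\rho|_\Delta$ is absolutely irreducible and that $\bar\rho$ takes values in a finite field $\mathbb F$.

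Let $R$ be the universal deformation ring of $\bar\rho|_\Delta$. It is noetherian and topologically generated by traces [Ma]. It is also unobstructed:

- If $U$ is affine, then $H^2(\Delta,\mathrm{ad}\,\bar\rho)=0$.
- If $U$ is projective, the trace map $H^2(\bar U,\mathrm{ad}\,\bar\rho)\to H^2(\bar U,\mathbb F)$ is an isomorphism, by duality and Schur's lemma. The trace of an obstruction is the obstruction to lifting the determinant. This vanishes because the pro-$\ell$ part of $\Delta^{\rm ab}$ is free over $\mathbb Z_\ell$.

So $R=W(\mathbb F)[[y_1,\dots,y_d]]$, where $W(\mathbb F)$ is the ring of Witt vectors.

For any lift $g$ of $\bar\rho(\phi)$, the rule $r\mapsto g^{-1}r(\phi\,\cdot\,\phi^{-1})g$ defines an automorphism $\Phi$ of $R$. The quotient $R_\Phi=R/(\Phi y_i-y_i)_i$ classifies the deformations that extend to lifts of $\bar\rho$ on $\pi_1(U)$. It has Krull dimension at least $1$.

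Suppose $R_\Phi/\ell$ had positive dimension. Normalizing a one-dimensional integral quotient would give a local map $R_\Phi\to\mathbb F'[[t]]$ with infinite image, for a finite field $\mathbb F'$. By Theorem 1, the associated representation has finite image on $\Delta$, so its traces on $\Delta$ lie in $\mathbb F'$. Since traces generate $R$, this is a contradiction.

Hence $R_\Phi$ is finite over $W(\mathbb F)$ and has dimension $1$, so it has a point of characteristic zero. Thus $\bar\rho$ lifts, and the lift is irreducible. By class field theory, a twist by a residually trivial character gives it a determinant of finite order. Now (A) proves (a).

**(b)** Reduction modulo $\ell$ preserves Swan conductors. So the cuspidal representation in (a) has conductor exponent at most $n+\mathrm{Sw}_v(\bar\rho)$ at each boundary point $v$. By [Ha], there are only finitely many cuspidal representations of bounded conductor up to twist. Their number does not involve $\ell$.

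**(c)** A bound on the Artin conductor fixes a curve $U$ and bounds the Swan conductors of all irreducible constituents. The constituents of a geometric representation are geometric. If a twist $\bar\rho\otimes\lambda$ is geometric, then $\lambda(\phi)\bar\rho(\phi)$ lies in the finite group $\bar\rho(\Delta)$. This leaves only finitely many $\lambda$. So (c) follows from (b). ∎

## 7. Proof of Theorem 3

We use a Lefschetz argument in the spirit of [HT2]. Let $H_\infty$ be the hyperplane at infinity of affine space $\mathbf A^d$. We quote two further results, which are used only in this section.

**(F)** (Hu–Teyssier [HT1], main theorem, in its version with finite coefficients.) Given $r$ and $c$, the dimensions of the groups $H^i_c(\mathbf A^2_{\bar k},\mathcal L)$ are uniformly bounded. Here $\mathcal L$ ranges over lisse sheaves of rank at most $r$, over finite fields of characteristic $\ell$, with ramification bounded by $cH_\infty$.

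**(G)** (Hiranouchi [Hi, Theorem 3.4].) A variety over $k$ has only finitely many étale covers of bounded degree with ramification bounded by $D$.

It suffices to bound $|\rho(\pi_1(\bar Y))|$ for semisimple $\rho$ with ramification bounded by $D$. Indeed, if $\rho$ is geometric, this bounds its whole image, and (G) applies. If $\rho$ is irreducible, a bounded power of a Frobenius lift centralizes the geometric image, so it is scalar. A twist of $\rho$ then has bounded image, and (G) applies again.

### Reduction to affine space

By [Ke], a dense open subset $Y'\subset Y$ admits a finite étale map $\nu:Y'\to\mathbf A^d$. Since $Y$ is normal, restricting to $Y'$ does not change the images. On the closure of $Y'$ in the product of the given compactification and $\mathbf P^d$, we have $D\le aH_\infty$ for some $a$. The fixed cover $\nu$ has ramification bounded by $a'H_\infty$ for some $a'$ [EK, §3].

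For a finite separable extension of local fields with absolute Galois groups $G_y\subset G_x$, the upper ramification groups satisfy $G_x^s\cap G_y\subset G_y^s$. Hence $\nu_*\rho$ has ramification bounded by $cH_\infty$, where $c=\max(a',a\deg\nu)$. After restriction to $Y'$, the constituents of $\rho$ occur in $(\nu_*\rho)^{ss}$. So it suffices to bound the geometric image of the latter. We may therefore assume $Y=\mathbf A^d$ and $D=cH_\infty$.

Put $\Delta=\pi_1(\mathbf A^d_{\bar k},0)$. Let $f_j:\mathbf A^d\to\mathbf A^{d-1}$ forget the $j$-th coordinate, and let $\Delta_j\subset\Delta$ be the kernel of $f_{j*}$. Setting the coordinates to zero one at a time shows that $\Delta=\Delta_1\cdots\Delta_d$. So it suffices to prove that, for each $j$, only finitely many restrictions $\rho|_{\Delta_j}$ occur.

Fix $j$, and write $L_s=f_j^{-1}(s)$ for $s\in\mathbf A^{d-1}(\bar k)$. The image of $\pi_1(L_s)$ lies in $\Delta_j$. In any given finite quotient of $\Delta$, the two groups have the same image for general $s$, by the homotopy sequence of the generic fibre [KL, Lemma 2].

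### Finitely many lines suffice

**Lemma 10.** *Given $r$ and $c$, there is a finite extension $k'/k$ with the following property. For every lisse $\overline{\mathbb F}_\ell$-sheaf $\mathcal L$ on $\mathbf A^d$ of rank at most $r$, with ramification bounded by $cH_\infty$, some $s\in\mathbf A^{d-1}(k')$ satisfies $\mathcal L^{\pi_1(L_s)}=\mathcal L^{\Delta_j}$.*

*Proof.* Put $\delta(s)=\dim H^0(L_s,\mathcal L)$. Its minimum is $\dim\mathcal L^{\Delta_j}$, and this is its value at general $s$. The case $d=1$ is trivial.

Suppose $d=2$. The sheaf $R^2f_{j!}\mathcal L^\vee$ has stalks of dimension $\delta(s)$. It therefore has a nonzero section supported at each point where $\delta$ is not minimal. By the Leray spectral sequence, the number of these points is at most
$$\dim H^0_c(\mathbf A^1_{\bar k},R^2f_{j!}\mathcal L^\vee)\le\dim H^2_c(\mathbf A^2_{\bar k},\mathcal L^\vee)+\dim H^2_c(\mathbf A^1_{\bar k},R^1f_{j!}\mathcal L^\vee).$$
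The first term on the right is bounded by (F). The second is at most the generic rank of $R^1f_{j!}\mathcal L^\vee$, which is at most $rc$ by Grothendieck–Ogg–Shafarevich. Let $b=b(r,c)$ be the resulting bound.

For general $d$, apply this to the plane above any axis-parallel line in $\mathbf A^{d-1}$. On that line, $\delta$ equals its minimum along the line at all but at most $b$ points. Take $|k'|>b$. Start from a global minimum of $\delta$ and move the coordinates into $k'$ one at a time, keeping $\delta$ minimal. ∎

### End of the proof

Every character of $\pi_1(\mathbf A^1_{\bar k})$ with values in $\overline{\mathbb F}_\ell^\times$ has $p$-power order. By Artin–Schreier–Witt theory, a character of order $p^a>1$ has Swan conductor at least $p^{a-1}$. So some integer $N=N(c)$ kills all such characters of slope at most $c$.

For two semisimple representations $V,V'$ in our family, put
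$$\mathcal L=\mathrm{Hom}(V,V')\oplus\bigoplus_{i=1}^n\Big((\wedge^iV)^{\otimes N}\oplus(\wedge^iV')^{\otimes N}\Big).$$
Its rank depends only on $n$ and $c$, and its ramification is bounded by $cH_\infty$. Let $k'$ be given by Lemma 10 for this rank.

By Theorem 2(b), the tuple
$$\big((V|_{\pi_1(L_s)})^{ss}\big)_{s\in\mathbf A^{d-1}(k')}$$
takes only finitely many values. Suppose $V$ and $V'$ give the same tuple. Choose $s$ as in Lemma 10 for $\mathcal L$.

Let $V_1\subset V$ be a $\pi_1(L_s)$-stable subspace. The line $(\det V_1)^{\otimes N}$ is fixed pointwise by $\pi_1(L_s)$, and hence by $\Delta_j$. So $V_1$ is $\Delta_j$-stable. By Clifford's theorem, $V$ is semisimple under $\Delta_j$. It is therefore semisimple under $\pi_1(L_s)$, and the same holds for $V'$.

Thus $V$ and $V'$ are isomorphic under $\pi_1(L_s)$. By the choice of $s$, the isomorphism is $\Delta_j$-equivariant. So only finitely many restrictions to $\Delta_j$ occur, and Theorem 3 follows. ∎
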